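\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\qedsymbol}{{\bf q.e.d.}}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\FH}{\mathfrak{H}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\imm}{Im}

\begin{document}

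\title{On Beilinson's conjecture for the symmetric square of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove the weak form of Beilinson's conjecture at $s=3$ for the symmetric
square of an elliptic curve over $\BQ$ without complex multiplication, and for
Rankin--Selberg products of weight two. The regulator has rank two. The
required classes in $K_3$ are integral. They are symbols of Borcherds products,
obtained from the coherent cohomology of the Siegel variety of genus three.

\medskip\noindent
Keywords: motivic cohomology, Beilinson's conjecture, Borcherds products,
toroidal compactifications, theta correspondence.
\end{abstract}

\noindent{\footnotesize Math.\ Subj.\ Class.\ (2020) numbers: 19F27 (11F27, 11F67, 14G35).}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

In \cite{W1}, Wildeshaus determined the graded pieces of the boundary motive of
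a Shimura variety. His reason was arithmetic. The extensions needed for
Beilinson's conjecture tend to be visible in the cohomology of non-compact
Shimura varieties, and one wants to have them in motivic cohomology. In this
article we construct such motivic classes, and prove the conjectured formula,
in a case where the regulator is a determinant of size two.

Let $E$ be an elliptic curve over $\BQ$ without complex multiplication, and let
$H^+\subset\Sym^2H^1(E(\BC),\BQ)$ be the plane fixed by complex conjugation.
Beilinson's regulator is a map
\[
r:H^3_{\CM/\BZ}\bigl(\Sym^2h^1(E),\BQ(3)\bigr)\longrightarrow H^+\otimes\BR ,
\]
whose source is a subspace of $K_3(E\times E)\otimes\BQ$. His conjecture
\cite{Be} says that $r\otimes\BR$ is bijective, with determinant
$L(\Sym^2E,3)$ modulo $\BQ^\times$. Its \emph{weak form} \cite{DS} asks for a
subspace of the source with these properties. We prove the weak form
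(Corollary~\ref{8cor}): there are classes $\xi_1,\xi_2$ such that
\[
\BQ\cdot r(\xi_1)\wedge r(\xi_2)=L(\Sym^2E,3)\cdot\Lambda^2H^+ .
\]
Theorem~\ref{8main} gives the corresponding result for $L(f\times g,3)$. Here
$f$ and $g$ are newforms of weight two and trivial character, without complex
multiplication, which are equal or are not twists of each other.

For $L(f\times g,s)$, Beilinson \cite{Be} treated $s=2$. Brunault--Chida
\cite{BC} and Kings--Loeffler--Zerbes \cite{KLZ} extended his method to higher
weights, in the range where the regulator has rank one. Deninger \cite{De}
treated complex multiplication. The value $L(\Sym^2E,3)$ was studied
numerically by Mestre and Schappacher \cite{MS}, whose computations are part of
the background of the elliptic Zagier conjecture \cite{W2}. For recent
numerical work on another case of rank two, see \cite{ABH}.

Our construction starts from a class $\gamma$ in the third coherent cohomology
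of weight two of the compactified Siegel variety of genus three. A vanishing
theorem on $\overline{\CM}_3$ moves $\gamma$ onto the boundary and the locus of
products of three elliptic curves (Theorem~\ref{4main}). There it becomes a
weakly holomorphic modular form in three variables. Taking Borcherds products in
each variable, we get a symbol in Milnor $K_3$ of the function field of a
product of two modular curves. Its tame symbols are governed by residues along
the boundary, which are Siegel modular forms of genus two divided by Igusa's
$\chi_5$. The central point is that all of them vanish in $K_2$
(Theorem~\ref{2main}). They are specializations of a single Steinberg symbol
$\{t,1-t\}$, where $t$ and $1-t$ are Borcherds products in signature $(14,2)$.
So the symbol is a class in motivic cohomology (Theorem~\ref{5main}). Its
regulator is a theta integral of $\gamma$ (Theorem~\ref{6main}). Serre duality
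turns the determinant of two regulators into an inner product of theta lifts,
and the formula of Rallis evaluates it.

Several ideas are borrowed. Symbols of Borcherds products were studied
systematically by Ma \cite{Ma}, who proposed them as an approach to Beilinson's
conjecture, and asked for Steinberg relations among them. Lifting automorphic
forms to algebraic cycles is Kudla's idea \cite{Ku}. Our theta kernel is
modelled on the forms of Kudla--Millson \cite{KM} and their transgressions
\cite{GS}. That rational structures on coherent cohomology should be measured by
regulators is the theme of \cite{HP}. The proof of integrality follows the
pattern of \cite{SS}. From \cite{W1} we take the problem, but not the theorems.

We do not prove that the regulator is injective. Thus we obtain the lower bound
$2$ for the rank of the motivic cohomology group, and no upper bound.

\section{Notations for motives and Borcherds products}\label{1}

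Multiplicative groups and $K$-groups are tensored with $\BQ$. We put
$e(x)=\exp(2\pi ix)$. Integrals over congruence quotients are divided by the
index of the group.

Fix newforms $f,g$ as in the introduction, of levels dividing $N$. Let $k$ be the
totally real field generated by their coefficients, and $Y=Y_0(N)$. The Chow
motive $M=M(f)\otimes M(g)$, with coefficients in $k$, is a direct factor of the
motive of $X_0(N)^2$. By Manin--Drinfeld, it is also cut out of the motive of
$Y\times Y$ by modular correspondences. We extend scalars from $\BQ$ to $k$
without mention, and prove identities in $k\otimes\BC$ for one embedding at a
time.

Let $H^+$ be the part of the Betti realization of $M$ fixed by complex
conjugation. It has dimension two over $k$, and
$H^3_{\CD}(M_{/\BR},\BR(3))=H^+\otimes_\BQ\BR$. Since $f$ and $g$ have no complex
multiplication, classes of curves on a product of modular curves project to zero
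in $M$ if $g$ is not a twist of $f$, and into $\Lambda^2M(f)$ if $g=f$. In the
second case $H^+$ lies in the symmetric square. So $H^+$ is orthogonal to all
curves. We represent its elements by harmonic forms. The integral part
$H_{\CM/\BZ}$ is that of Scholl \cite{Sch}. It is stable under correspondences,
and may be tested on a regular proper model over a finite extension.

Let $(U,Q)$ be a rational quadratic space of signature $(d,2)$, with
$(x,x)=2Q(x)$. Modular forms for $U$ are homogeneous functions on a component of
the cone $\{z\in U_\BC : Q(z)=0,\ (z,\bar z)<0\}$. Let $\CS(U^j)$ be the Weil
representation on Schwartz functions on $(U\otimes\BA_f)^j$. For $\tau=u+iv$ and
$\phi\in\CS(U)$, put
\[
\vartheta(\phi)=v\sum_{x\in U}\phi(x)\,e(Q(x)\tau)\,e^{-2\pi vR(x)},
\qquad R(x)=\frac{2|(x,z)|^2}{|(z,\bar z)|}.
\]
The form $Q+R$ is positive definite. An \emph{input} is a weakly holomorphic
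modular form $F=\sum_mF_m\,e(-m\tau)$ of weight $1-d/2$ and type $\CS(U)$, with
$\BQ$-valued $F_m$. Let $I(U)$ be the space of inputs. For $x\in U$ write
$F(x)=F_{Q(x)}(x)$. For a tensor $\rho$ of inputs, $\rho(x)$ denotes this
evaluation in the first factor.

For $d\geq2$, Borcherds \cite[Thm.~13.3]{Bo} attaches to $F$ a meromorphic modular
form $\Psi(F)$ with the following properties.

\smallskip\noindent
(B1) Its weight is $w(F)=F(0)/2$, and its divisor is
$\frac12\sum_{Q(x)>0}F(x)\,x^\perp$.

\smallskip\noindent
(B2) Fix a smooth function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$. Integrating over the standard fundamental domain, we have
\begin{align*}
G_T(F)&:=-\frac14\int\chi(v-T)\,\vartheta(F)\,\frac{du\,dv}{v^2}\\
&=\log|\Psi(F)|+w(F)\bigl(\tfrac12\log|(z,\bar z)|-c_T\bigr)+O(e^{-\varepsilon T}),
\end{align*}
where $2c_T=\int_1^\infty\chi(v-T)\,dv/v-\Gamma'(1)-\log\pi$. This holds with all
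derivatives, locally uniformly off the hyperplanes in (B1).

\smallskip\noindent
(B3) Let $\ell$ be a sufficiently divisible isotropic vector. On $(z,\ell)=1$,
in a Weyl chamber near the cusp $\ell$,
\[
\Psi(F)=C\,e((\varrho,z))\prod_y\bigl(1-e((y,z))\bigr)^{F(y)},\qquad
|C|=\prod_{0<a<1}|1-e(a)|^{F(a\ell)/2}.
\]
Here $y$ runs through the elements of $\ell^\perp/\BZ\ell$ which are positive on
the chamber. The Weyl vector $\varrho$ depends only on the sums of the $F_m$ over
the cosets of $\BQ\ell/\BZ\ell$.

\smallskip
Let $\CC\subset\BC^\times\otimes\BQ$ be spanned by the numbers $1-\zeta$, for roots of
unity $\zeta\neq1$. It contains $\BQ^\times$, and its elements are determined by
their absolute values. Call a form \emph{normalized} if its leading coefficients
$C$ at all cusps lie in $\CC$.

Suppose $U=U_0\oplus\Lambda$, with $\Lambda$ positive definite. For
$\phi\in\CS(U)$ put $\phi^\Lambda(y)=\sum_{x\in\Lambda}\phi(y+x)e(Q(x)\tau)$, and
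likewise in higher genus. This gives a map $F\mapsto F^\Lambda$ from $I(U)$ to
$I(U_0)$. The \emph{quasi-pullback} $\Psi(F)^\Lambda$ is the restriction to the
cone of $U_0$ of
\[
\Psi(F)\prod_{x\in(\Lambda-0)/\pm1}\bigl(2\pi(x,z)\bigr)^{-F(x)} .
\]

\begin{Lemma}\label{1A}
Assume that $U$ contains an isotropic plane.\\
(a) There is a unique normalized choice of $\Psi(F)$.\\
(b) If $U_0$ is isotropic, then $\Psi(F)^\Lambda$ is normalized, and depends only
on $F^\Lambda$. We denote it by $\Psi(F^\Lambda)$.
\end{Lemma}

\begin{proof}
By (B3), quasi-pullback preserves leading coefficients modulo $\CC$. Indeed, the
factors with $y\in\Lambda+\BQ\ell$ either become numbers $1-\zeta$, or cancel
against the factors $2\pi(x,z)$.

(a) Any two isotropic lines are joined by a chain of isotropic planes. So it
suffices to compare the leading coefficients at two lines in one plane. By
quasi-pullback, we may assume $U$ split of dimension four. Then $\Psi(F)$ is a
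form on $\FH\times\FH$. Its leading coefficient in one variable is a modular form
in the other, without zeros or poles in $\FH$. This is a constant times a product
of Siegel units and a power of $\Delta$, and such a product is normalized.

(b) On the cone of $U_0$ we have $\vartheta(F)=\vartheta(F^\Lambda)$. Near this
cone, a vector $x\in\Lambda-0$ contributes to the integral in (B2) the term
$F(x)\int_1^\infty e^{-2\pi vR(x)}dv/v=F(x)(\Gamma'(1)-\log 2\pi R(x))+o(1)$. On the
cone, it contributes $F(x)\int_1^\infty\chi(v-T)\,dv/v$. Comparing the two, we see
that $\Psi(F)^\Lambda$ satisfies (B2) for $F^\Lambda$. A normalized form is
determined by its absolute value.
\end{proof}

From now on all Borcherds products are normalized, and $V=M_2(\BQ)$ with
$Q=\det$. For $x\in V$ with $Q(x)>0$, write $F^x=F^{\BQ x}\in I(x^\perp)$. For
$Q(x)=0$, define $F^x\in I(V)$ by averaging over the translations by $\BZ x$, and
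multiplying by the characteristic function of $\{y:(x,y)\in\widehat\BZ\}$. Thus
$F^0=F$. On tensors, these operations are applied to every factor.

\section{Steinberg relations among Borcherds products}\label{2}

Let $\chi_5$ be the product of the ten even theta constants of genus two. Its
character is the sign $\mathrm{sgn}$ of $Sp_4(\mathbb F_2)=\mathfrak S_6$. It
vanishes simply along the orbit of the diagonal $\FH\times\FH$, and nowhere else.
Its normal derivative there is a multiple of
$(\Delta(\tau_1)\Delta(\tau_2))^{1/2}$.

\begin{Def}
A tensor $\rho\in\Lambda^2I(U)$ is a \emph{residue} if there is a cusp form $G$ of
genus two, of weight $8-\frac12\dim U$ and type $\CS(U^2)\otimes\mathrm{sgn}$, with
\[
\rho=G|_{\FH\times\FH}\,\big/\,(\Delta(\tau_1)\Delta(\tau_2))^{1/2}.
\]
\end{Def}

\begin{Thm}\label{2main}
Let $U$ be $V$, or $x^\perp\subset V$ with $Q(x)>0$. If $\rho\in\Lambda^2I(U)$ is a
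residue, then $\Psi(\rho)$ is a rational combination of elements $t\wedge(1-t)$,
with $t$ and $1-t$ Borcherds products of weight zero, and of elements
$c\wedge c'$ with $c,c'\in\overline\BQ^\times$. In particular, it vanishes in $K_2$.
\end{Thm}

Three lemmas prepare the proof. Let $L$ be the lattice
$M_2(\BZ)\oplus E_8\oplus D_4$, of signature $(14,2)$, and $V'=L\otimes\BQ$. The
three non-zero classes $\mu_1,\mu_2,\mu_3$ of $L^\vee/L$ have $Q\equiv\frac12$, and
pair to $\frac12$ with each other. Let $\phi_i$ be their characteristic functions.
The standard generators of $SL_2(\BZ)$ both act on $\phi_i-\phi_j$ by $-1$. Hence
\[
F_{ij}=\Delta^{-1/2}(\phi_i-\phi_j)
\]
is an input. The product $\Psi(F_{ij})$ has weight zero and divisor $Z_i-Z_j$.
Here $Z_i$ is the union of the $x^\perp$ with $x\in\mu_i+L$ and $Q(x)=\frac12$.

\begin{Lemma}\label{2A}
$\Psi(F_{13})=t$ and $\Psi(F_{23})=1-t$ for some modular function $t$.
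\end{Lemma}

\begin{proof}
Let $\Gamma\subset O^+(L)$ be the discriminant kernel. By Kneser's theorem (see
\cite{GHS}), it is generated by reflections in vectors with $Q=1$. Their mirrors
are not components of any $Z_i$, so $\Psi(F_{ij})$ has trivial character. By
Eichler's criterion, each $Z_i$ is irreducible modulo $\Gamma$.

The reflection in a component of $Z_2$ preserves $L$, and exchanges $\mu_1$ and
$\mu_3$. By (B2), it inverts $|\Psi(F_{13})|$. So $\Psi(F_{13})$ is a constant of
absolute value one on $Z_2$. By Lemma~\ref{1A}, this constant is a root of unity.
Let $t$ be the representative which equals $1$ on $Z_2$. Then
$(1-t)/\Psi(F_{23})$ is holomorphic, hence constant by Koecher's principle. On
$Z_1$, the numerator is $1$ and the denominator is a root of unity.
\end{proof}

Put $\Phi_L=(\phi_1-\phi_3)\wedge(\phi_2-\phi_3)\in\CS(V'^2)$. The group
$Sp_4(\BZ)$ is generated by $SL_2(\BZ)^2$ and the translation of the off-diagonal
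entry by $1$, which acts on $\Phi_L$ by $-1$. So $\Phi_L$ transforms by
$\mathrm{sgn}$.

\begin{Lemma}\label{2B}
The $\mathrm{sgn}$-isotypic part of $\CS(V'^2)$ is spanned by the $\Phi_{L'}$, for
lattices $L'\subset V'$ isometric to $L$.
\end{Lemma}

\begin{proof}
As $L$ is unique in its genus, we must show that $\Phi_L$ generates this space
under $O(V')(\BA_f)$. The question is local. For odd $p$, Howe's theorem says that
the $Sp_4(\BZ_p)$-invariants are generated by the characteristic function of
$L_p^2$ \cite[Chap.~5]{MVW}. For $p=2$, note that $\mathrm{sgn}$ is a cuspidal
representation of $Sp_4(\mathbb F_2)$, since every unipotent radical contains a
transvection. Its compact induction to $Sp_4(\BQ_2)$ is therefore irreducible and
supercuspidal. The $\mathrm{sgn}$-isotypic part is the full theta lift of this
representation, which is irreducible \cite[Chap.~3, IV.4]{MVW}.
\end{proof}

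\begin{Lemma}\label{2C}
Let $\Lambda$ be positive definite, of dimension $l\geq12$. Every cusp form $G$ of
genus two and weight $l/2$, for a congruence subgroup, is the theta series of
some element of $\CS(\Lambda^2)$.
\end{Lemma}

\begin{proof}
This is B\"ocherer's argument \cite{Boe}. As $l>10$, the Siegel--Weil formula in
genus four holds in its convergent form. As $\Lambda_p$ has Witt index at least
four, every local section of the degenerate principal series is a Siegel--Weil
section. At a large finite set $S$ of primes, choose sections supported near the
base point of the open orbit of $Sp_4\times Sp_4$. Restrict the Eisenstein series
to $\FH_2\times\FH_2$, and take the Petersson product with $G$ in one variable.
The result is a theta series. By the basic identity of the doubling method, it is
also a non-zero constant times $L^S(l/2-2,G,\mathrm{St})\,G$, if $G$ is an
eigenform. The Euler product converges absolutely, since $l/2-2>3$.
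\end{proof}

\begin{proof}[Proof of Theorem~\ref{2main}]
Write $V'=U\oplus\Lambda$. By Lemma~\ref{2C}, $G=\Phi^\Lambda$ for some
$\Phi\in\CS(V'^2)$. After averaging, $\Phi$ transforms by $\mathrm{sgn}$. By
Lemma~\ref{2B}, $\rho$ is then a combination of tensors
$F_{13}^\Lambda\wedge F_{23}^\Lambda$, for various lattices $L'$. All these tensors
are rational, so we may take rational coefficients. By Lemmas~\ref{1A} and
\ref{2A}, it remains to consider $t^\Lambda\wedge(1-t)^\Lambda$.

Let $P_i$ be the product of the linear forms $2\pi(x,z)$ for the components of
$Z_i$ with $x\in\Lambda$. These are pairwise coprime homogeneous polynomials in the
normal coordinates. The part of lowest degree of
\[
t^\Lambda P_1+(1-t)^\Lambda P_2-P_3
\]
vanishes. There are thus three possibilities. If all $P_i$ equal $1$, then
$(1-t)^\Lambda=1-t^\Lambda$. If exactly two equal $1$, then one of $t^\Lambda$,
$(1-t)^\Lambda$ and their quotient is $\pm1$, and the wedge is zero. Otherwise all
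$P_i$ have the same positive degree. Then $P_1$ and $P_2$ are linearly
independent, so $t^\Lambda$ and $(1-t)^\Lambda$ are constants in $\CC$. Finally,
$K_2(\overline\BQ)=0$.
\end{proof}

\section{Notations for Siegel varieties}\label{3}

Let $n$ be a sufficiently divisible multiple of $5$. For $j\leq3$, let $A_j$ be
Igusa's toroidal compactification of $\Gamma(n)\backslash\FH_j$, which is smooth
and projective. Write $A=A_3$. Let $\omega$ be the Hodge line bundle, $\lambda$ its
class, and $D$ the reduced boundary multiplied by $n$. Thus $D$ is the pull-back
of the boundary of level one, and $K_A=\omega^4(-D/n)$.

Let $W\subset R\subset A$ be the closures of the loci of products of three
elliptic curves, and of all decomposable varieties. Then $W$ is a disjoint union
of copies of $A_1^3$, transversal to the boundary. The normalization of $R$ is a
disjoint union of copies of $A_1\times A_2$. Outside $W$, the variety $R$ is
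smooth. Along $W$, it is locally the product of $W$ with the three coordinate
axes. In the interior, this is the uniqueness of the decomposition of a
principally polarized variety. At the boundary, one reads it off from the toric
coordinates. Up to $GL_3(\BZ)$, the only cones whose strata meet $R$ are faces of
$\langle e_1^2,e_2^2,e_3^2,(e_2-e_3)^2\rangle$, and the branch $z_{12}=z_{13}=0$
has the equations $e(z_{12}/n)=e(z_{13}/n)=1$.

We use the models over $\BQ$ for which rational modular forms are those with
rational Fourier coefficients. Put
\[
H=\varinjlim_nH^3(A,K_A\otimes\omega^{-2}),
\]
and let $H_!$ be its image in $\varinjlim H^3(A,\omega^2)$. We need the following
facts from \cite{Ha}. These two limits are computed by rapidly decreasing and by
slowly increasing Dolbeault forms, respectively. Serre duality between them is
the rational pairing
\[
\langle\gamma,\theta\rangle=(2\pi i)^{-6}\int\gamma\wedge\theta .
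\]
It induces a perfect alternating pairing on $H_!$. The $Sp_6(\BA_f)$-module $H_!$
is semisimple, and each of its classes is represented by a square integrable
harmonic automorphic form.

The group $\mathrm{Aut}(\BC)$ acts semilinearly on $H$, and on $\CS(V^3)$ through
the values of functions. Both actions conjugate $Sp_6(\BA_f)$ by the same diagonal
similitude, given by the cyclotomic character. Hence
$(H\otimes\CS(V^3))^{Sp_6(\BZ)}$ has a $\BQ$-structure.

\section{Coherent cohomology and products of elliptic curves}\label{4}

\begin{Thm}\label{4main}
The map $H^3(A,I_W\otimes\omega^2(-\frac25D))\to H^3(A,\omega^2)$ is zero.
\end{Thm}

\begin{proof}
We use the vanishing theorem of Kawamata and Viehweg three times. It says that
$H^i(\CO(-\lceil P\rceil))=0$ below the dimension, if $P$ is a nef and big
$\BQ$-divisor whose fractional part has simple normal crossings.

First we pass from $I_W$ to $I_R$. The sheaf $I_W/I_R$ is the direct image of the
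ideals of $A_1\times W_2$ in the copies of $A_1\times A_2$, where $W_2$ is the locus
of products. The divisor of $\chi_5^2$ gives $10\lambda=D+2W_2$ on $A_2$. So
$\frac25D+\frac45W_2-2\lambda$ is nef and big, and
$H^2(A_2,\omega^2(-\frac25D-W_2))=0$. On $A_1$, the bundle $\omega^2(-\frac25D)$ has
negative degree. By K\"unneth, $H^3(I_W/I_R\otimes\omega^2(-\frac25D))=0$. It thus
suffices to prove the theorem for $I_R$.

Consider the stack $\overline{\CM}_3$, with boundary $\delta_0+\delta_1$ and
hyperelliptic divisor $\mathcal H$. We have \cite{HM,CH}
\[
9\lambda=\mathcal H+\delta_0+3\delta_1,\qquad
28\lambda|_{\mathcal H}=3\xi_0+8\xi_1+8\delta_1,\qquad
\delta_0|_{\mathcal H}=\xi_0+2\xi_1 .
\]
The hyperelliptic involution acts on the deformation space of a stable curve as a
reflection. If it exchanges two nodes, with parameters $t_1,t_2$, then
$\mathcal H=\{t_1=t_2\}$ and $\xi_1=\{t_1=t_2=0\}$. Otherwise $\mathcal H$ is
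transversal to the boundary. Blow up $\xi_1$. Call $\mathcal E$ the exceptional
divisor, and keep the old names for strict transforms. All these divisors now have
normal crossings, and
\[
9\lambda=\mathcal H+\delta_0+3\mathcal E+3\delta_1,\qquad
\delta_0|_{\mathcal H}=\xi_0,\qquad \mathcal E|_{\mathcal H}=\xi_1 .
\]
Let $\widetilde M$ be a toroidal resolution of the normalization of this stack in
the cover of level $n$. The pull-back of $\mathcal H$ remains smooth, reduced and
transversal to the boundary. The Torelli map extends to a generically finite
surjection $\widetilde M\to A$, under which $D$ pulls back to
$\delta_0+2\mathcal E$ \cite{Na}. It is injective on $H^3(\omega^2)$, and it maps
$I_R(-\frac25D)$ into $\CO(-J)$, where $J$ is the first of the divisors
\[
J=\tfrac25\delta_0+\tfrac45\mathcal E+\delta_1,\qquad
P=\tfrac14(\delta_0+3\mathcal E+3\delta_1),\qquad
P'=\tfrac1{10}(3\xi_0+8\xi_1+8\delta_1).
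\]
Note that $J\geq P$ and $J|_{\mathcal H}\geq P'\geq P|_{\mathcal H}$. Since
$P+\frac14\mathcal H=\frac94\lambda$ and $P'=\frac{14}5\lambda$, we get
\[
H^3\bigl(\widetilde M,\omega^2(-\lceil P\rceil-\mathcal H)\bigr)=0,\qquad
H^3\bigl(\mathcal H,\omega^2(-\lceil P'\rceil)\bigr)=0 .
\]
Take a class in $H^3(\widetilde M,\omega^2(-J))$. By the second equality, its image
in $H^3(\widetilde M,\omega^2(-\lceil P\rceil))$ restricts to zero on $\mathcal H$.
By the first, this image is zero.
\end{proof}

Fix a rational class $\gamma\in(H\otimes\CS(V^3))^{Sp_6(\BZ)}$, and represent it by
an invariant smooth form on $A$. Let $\widehat A$ be the blow-up of $A$ along $W$,
with exceptional divisor $\widehat W$.

\begin{Cor}\label{4A}
There is an invariant smooth $(0,2)$-form $\alpha$ on $\widehat A$, with values in
$K_{\widehat A}(\widehat W+\frac25D)\otimes\omega^{-2}\otimes\CS(V^3)$, such that
$\db\alpha=\gamma$. It can be chosen so that the class of its residue along
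$\widehat W$ is a rational element $\bF$ of
\[
H^2\bigl(\widehat W,K_{\widehat W}\otimes\omega^{-2}(\tfrac25D)\bigr)\otimes\CS(V^3)
=H^0\bigl(W,K_W\otimes\omega^{-2}(\tfrac25D)\bigr)\otimes\CS(V^3).
\]
\end{Cor}

\begin{proof}
By Theorem~\ref{4main} and Serre duality on $\widehat A$, the class $\gamma$ lies
in the image of the connecting map of the residue sequence. Choose a rational
invariant preimage $\bF$, and then $\alpha$ accordingly.
\end{proof}

Restrict $\bF$ to the diagonal $\FH^3$, and divide by $\prod2\pi i\,d\tau_j$.
Invariance under $SL_2(\BZ)^3$ and under permutation matrices shows that
\[
\bF\in\Lambda^3I(V).
\]
Its order of pole in each variable is less than $\frac25$.

\begin{Prop}\label{4B}
Let $x\in V$, with $Q(x)\geq0$.\\
(a) The tensor $\bF(x)^x$ is a residue.\\
(b) If $\rho\in\Lambda^2I(V)$ is a residue, then $\rho(x)^x=0$.
\end{Prop}

\begin{proof}
(a) Write $Z=\left(\begin{smallmatrix}\tau&{}^tw\\w&Z'\end{smallmatrix}\right)$, with
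$Z'\in\FH_2$. If $Q(x)>0$, define a form with values in $\CS((x^\perp)^2)$ by
\[
\alpha^x(y)=\sum_{t\in\BQ^2}\alpha(x,y+tx)\,
e\bigl(Q(x)(\tau+2\,{}^tt\,w+{}^ttZ't)\bigr).
\]
If $Q(x)=0$, let $\alpha^x$ be the average of $\alpha(x,\cdot)$ defined in
Section~\ref{1}. By the transformation law of theta functions, $\alpha^x$ is
invariant under the integral Heisenberg group. It is modular of genus two, the
weight being raised by $\frac12$ if $Q(x)>0$.

Let $(w,Z')$ vary in a compact set. Near $q=e(\tau/n)=0$, the locus $W$ is given by
the conditions that $Z'$ be a product and that $w\in\BZ^2+Z'\BZ^2$. Apart from its
integrable singularity along $W$, the form $\alpha^x$ is a power of $q$ times a
smooth form. Take its residue along $q=0$, that is, the limit of its integrals over
the circles $|q|=\varepsilon$. Then integrate over the fibres
$\BC^2/(\BZ^2+Z'\BZ^2)$. We get a modular current $\beta$ of type $(3,0)$ on $\FH_2$.

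As a current, $\db\alpha$ is the sum of $\gamma$ and a non-zero multiple of
$\bF\,\delta_W$. Both of our operations commute with $\db$ up to sign, and
$\gamma$ has no residue. So $\db\beta$ is carried by the locus of products, and its
density on the diagonal is a non-zero multiple of $\bF(x)^x$. Thus $\beta$ is
meromorphic, with simple poles along this locus. By Koecher's principle,
$G=\chi_5\beta$ is a holomorphic modular form, of the required weight and type.
Since $\frac25<\frac12$, its restriction to the diagonal vanishes at the cusp. So
the Siegel operator kills $G$, and $G$ is a cusp form.

(b) Apply the same construction in genus two to the meromorphic form
$G\,dZ/\chi_5$. The residue along $q=0$ is a differential on the curve
$\BC/(\BZ+Z'\BZ)$, with a pole at the origin only. Its residue there is a non-zero
multiple of $\rho(x)^x$, which must therefore vanish.
\end{proof}

\section{Classes in motivic cohomology}\label{5}

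We parametrize the lines in the cone of $V$ by $z={}^t(s_1,1)\,(s_2,1)$, with
$(s_1,s_2)\in\FH\times\FH$. The group $GL_2\times GL_2$ acts on $V$ by the
similitudes $x\mapsto h_1x\,{}^th_2/\det h_2$. Let $K^0\subset SO(V)(\BA_f)$ come from
the pairs in $K_0(N)^2$ of equal determinant. Put
\[
\Delta_0=(\Delta(s_1)\Delta(s_2))^{1/12},\qquad\psi(F)=\Psi(F)/\Delta_0^{w(F)} .
\]
Assume that $\gamma$ is invariant under $K^0$, and choose $\bF$ invariant too. Let
$\xi$ be the class of $\psi(\bF)$ in Milnor $K_3$ of the field of modular functions
on $\FH\times\FH$ over $\BQ^{ab}$.

\begin{Thm}\label{5main}
The symbol $\xi$ comes from a class in $H^3_\CM(Y\times Y,\BQ(3))$. The projection
$\xi_\gamma$ of such a class to $H^3_\CM(M,\BQ(3))$ is integral.
\end{Thm}

\begin{Lemma}\label{5A}
The tame symbol of $\xi$ along every divisor $x^\perp$ vanishes.
\end{Lemma}

\begin{proof}
Use the local equation $2\pi(x,z)$. The order of $\Psi(F)$ is $\sum_{a>0}F(ax)$, and
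its leading term is $\Psi(F^x)\prod_{b>0}b^{F(bx)}$. Here $a$ and $b$ are rational.
Modulo wedges of constants, and before dividing by powers of $\Delta_0$, the tame
symbol is therefore a rational combination of
\[
\sum_{a>0}\Psi\bigl(\bF(ax)^x\bigr)\qquad\text{and}\qquad
\sum_{b>0}\,b\wedge\sum_{a>0}\Psi\bigl(\bF(bx)(ax)^x\bigr).
\]
The first vanishes in $K_2$, by Proposition~\ref{4B}~(a) and Theorem~\ref{2main}.
The same results show that $\Psi(\bF(bx)^x)$ involves only forms of weight zero.
Contracting with the weight, we get $\sum_{a\in\BQ}\Psi(\bF(bx)(ax)^x)=0$. The term
$a=0$ comes from $-\bF(0)(bx)^x$, which is zero by Proposition~\ref{4B}. The terms
for $a$ and $-a$ agree. So the second expression vanishes as well.
\end{proof}

A $p$-adic valuation of the field of constants extends to modular functions, by
taking the minimum over the Fourier coefficients at a cusp. We call these
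extensions, in one or two variables, \emph{Gauss valuations}.

\begin{Lemma}\label{5B}
The tame symbol of $\xi$ at every Gauss valuation $\nu$ vanishes.
\end{Lemma}

\begin{proof}
After translation by $SL_2(\BZ)^2$, we may take the cusp $(\infty,\infty)$. Write
$\psi(F)=C(F)\psi_0(F)$, where $\psi_0(F)$ has leading coefficient one. By (B3),
$\psi_0(F)$ is a unit for $\nu$. Moreover, $\nu(C(F))$ is a linear combination of the
$F(x)$, for $x=a\ell$ with $e(a)$ of $p$-power order, including $x=0$. It thus
suffices to show that the reduction $\bar\psi_0(\bF(x))$ vanishes in $K_2$ for such
$x$.

Since $e(a)$ reduces to $1$, the products (B3) for $F$ and for $F^x$, without their
constants, have the same reduction. Hence
\[
\bar\psi_0(F)=\bar\psi_0(F^x)\,\bar\Delta_0^{\,w(F^x)-w(F)} .
\]
The terms of $\bar\psi_0(\bF(x))$ containing $\bar\Delta_0$ come from
$(\bF(x)^x)(0)$ and from $\bF(0)(x)^x$. Both vanish by Proposition~\ref{4B}. What
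remains is the specialization of $\psi(\bF(x)^x)$, which is zero in $K_2$ by
Theorem~\ref{2main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{5main}]
At $(\infty,\infty)$, the vectors in (B3) are
$y=\left(\begin{smallmatrix}a&b\\c&0\end{smallmatrix}\right)$, with
$(y,z)=a-cs_1-bs_2$. An automorphism of $\BQ^{ab}$ with cyclotomic character $d$
replaces $a$ by $da$. So it acts on Borcherds products as the element
$(\mathrm{diag}(d,1),\mathrm{diag}(d,1))$ of $K^0$ acts on inputs. Therefore $\xi$ is
invariant under the Galois group and under $\Gamma_0(N)^2$. It descends to
$K_3^M(\BQ(Y\times Y))$, and it is unramified by Lemma~\ref{5A}. In the coniveau
spectral sequence, the remaining obstruction to lifting $\xi$ lies in the groups
$H^0_\CM(\cdot,\BQ(1))$ of closed points, which are zero.

For integrality, pull $\xi_\gamma$ back to $X(n)^2$. Take a number field over which
$X(n)$ has a regular semistable model $\mathcal X$, with smooth components including
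those of the Gauss valuations. Blowing up the double points of
$\mathcal X\times\mathcal X$ gives a regular model. The obstruction to integrality
lies in the groups $CH_0(\cdot,2)$ of its closed fibres. These inject into the sum
of the $K_2$ of the function fields of the components.

Fix a fibre of $\mathcal X$, in characteristic $p$, with dual graph $\Gamma$. Let
$C,C'$ be two of its components, with the nodes removed. The tame symbol along
$C\times C'$ lies in $H^2_\CM(C\times C',\BQ(2))$. By \cite{So}, this group is
$\CO(C)^\times\otimes\CO(C')^\times$. So the tame symbol is determined by its double
residues at pairs of nodes. The same residues determine the tame symbols along
the exceptional components, which are toric. They form an element
$c\in H_1(\Gamma,\BQ)^{\otimes2}$, and we must show that $c=0$.

Call an edge \emph{cuspidal} if one of its ends is a Gauss valuation. Modular
correspondences permute the Gauss valuations. So by Lemma~\ref{5B}, $c$ vanishes on
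pairs of cuspidal edges. It now suffices to show that a cycle in $\Gamma$ which
vanishes on all cuspidal edges is zero. As $n$ varies, such cycles form an
$SL_2(\BA_f)$-submodule of the toric part of the cohomology of the modular tower.
Every constituent of that part is the Steinberg representation at $p$ \cite{Ca}. A
non-zero submodule would thus contain a non-zero cycle of level
$\Gamma_0(p)\cap\Gamma(m)$, with $p\nmid m$. But in the model of Deligne and Rapoport
at this level, all components are Gauss valuations.
\end{proof}

\section{The regulator as a theta integral}\label{6}

For functions $G_1,G_2,G_3$ on a complex surface, put
\[
r(G_1,G_2,G_3)=2\,\Omega^{2,0}-\Omega^{1,1}+2\,\Omega^{0,2},\qquad
\Omega=\sum_{\text{cyclic}}G_1\,dG_2\wedge dG_3 .
\]
Up to a rational factor, the regulator of a symbol $\{\psi_1,\psi_2,\psi_3\}$ is
represented by this form, with $G_j=\log|\psi_j|$ \cite{Go}. Call a $2$-form on a
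product of curves \emph{mixed} if it has degree one in each variable.

We work in the Fock model of the Weil representation for $V_\BR^3$, at the base
points $s_j=i$ and $Z=i$. It consists of the polynomials in four independent vectors
$a,\bar a,b,\bar b\in\BC^3$. The first two belong to the negative plane, and the last
two to the positive plane. The group $U(3)$ acts on the two pairs by mutually dual
representations. Put $\omega_j=ds_j/\imm s_j$ and $\kappa=d\bar Z$, and write
$[uv]={}^tu\,\kappa\,v$. With a suitable scaling of the variables
\cite[Thm.~7.1]{KM}, the operator $\db$ on $\FH_3$ is a combination of $[a\bar a]$
and $[\partial_b\partial_{\bar b}]$. The operator $d$ on $\FH\times\FH$ is
$\mathsf d+\mathsf d'$, where
\[
\mathsf d=(a\cdot b)\,\omega_1+(a\cdot\bar b)\,\omega_2+
(\bar a\cdot\bar b)\,\bar\omega_1+(\bar a\cdot b)\,\bar\omega_2 .
\]
The four coefficients of $\mathsf d'$ are multiples of
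$\partial_{\bar a}\cdot\partial_{\bar b}$, $\partial_{\bar a}\cdot\partial_b$,
$\partial_a\cdot\partial_b$ and $\partial_a\cdot\partial_{\bar b}$, in this order.

Define two cubic covariants by
\[
\mathsf A(u)=[ue_1][ue_2][ue_3],\qquad \mathsf B(v\times w)=[vv][vw][ww],
\]
and denote the associated symmetric trilinear forms by the same letters. With
$\mathbf m=b\times\bar b$ and $\mathbf n=a\times\bar a$, set
\begin{align*}
\varphi={}&6\,\mathsf A(a,a,\mathbf m)\,\omega_1\omega_2
+3\,\mathsf B(b,b,\mathbf n)\,\omega_1\bar\omega_2\\
&-3\,\mathsf B(\bar b,\bar b,\mathbf n)\,\bar\omega_1\omega_2
-6\,\mathsf A(\bar a,\bar a,\mathbf m)\,\bar\omega_1\bar\omega_2 .
\end{align*}
This element is invariant under $O(2)\times O(2)$, and has weight two under $U(3)$.
For $\phi\in\CS(V^3)$, let $\theta(\phi)$ be the theta series of
$(4\pi)^{-3}\varphi\otimes\phi$. It is a $(0,3)$-form of weight two on $\FH_3$, with
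values in mixed forms on $\FH\times\FH$. For a rapidly decreasing mixed form $\eta$
on $S=Y(n)^2$, put $\theta(\eta,\phi)=\int_S\theta(\phi)\wedge\eta$.

\begin{Lemma}\label{6A}
(a) If $\eta$ is closed, then $\theta(\eta,\phi)$ is $\db$-closed.\\
(b) The restriction of $\theta(\phi_1\otimes\phi_2\otimes\phi_3)$ to the diagonal
$\FH^3$ is the mixed part of
\[
r\bigl(\vartheta(\phi_1),\vartheta(\phi_2),\vartheta(\phi_3)\bigr)
\prod_j\frac{d\bar\tau_j}{4\pi v_j^2}.
\]
\end{Lemma}

\begin{proof}
(a) The product $[uu]\,\mathsf B(\beta)$ vanishes when $u\cdot\beta=0$. So it equals
$(u\cdot\beta)\,\mathsf C(u;\beta,\beta)$, with $\mathsf C$ trilinear and symmetric
in its last two arguments. Polarizing gives
\[
3\,[a\bar a]\,\mathsf B(b,b,\mathbf n)=
(a\cdot b)\,\mathsf C(\bar a;b,\mathbf n)+(\bar a\cdot b)\,\mathsf C(a;b,\mathbf n).
\]
Next, $\mathsf C(u;u\times v,u\times v)=-2\,[vv]\,\mathsf A(u)$. Indeed, both sides
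equal $2\kappa_{13}\kappa_{11}\kappa_{12}\kappa_{22}$ for $(u,v)=(e_1,e_2)$.
Polarizing this identity and $[uv]\,\mathsf A(u)=0$ gives
\[
6\,[a\bar a]\,\mathsf A(a,a,\mathbf m)=\mathsf C(a;a\times\mathbf m,\mathbf n)
=(a\cdot\bar b)\,\mathsf C(a;b,\mathbf n)-(a\cdot b)\,\mathsf C(a;\bar b,\mathbf n).
\]
These formulae and their conjugates say that $-[a\bar a]\,\varphi$ is the mixed part
of $\mathsf d\wedge\varphi'$, where
\[
\varphi'=\mathsf C(a;b,\mathbf n)\,\omega_1+\mathsf C(a;\bar b,\mathbf n)\,\omega_2
-\mathsf C(\bar a;\bar b,\mathbf n)\,\bar\omega_1
-\mathsf C(\bar a;b,\mathbf n)\,\bar\omega_2 .
\]
Both $[\partial_b\partial_{\bar b}]\,\varphi$ and the mixed part of
$\mathsf d'\varphi'$ vanish. Each of their terms either differentiates in an absent
variable, or contracts a symmetric tensor with an alternating one. So $\db\varphi$
is a multiple of the mixed part of $d\varphi'$. Now integrate by parts.

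(b) For diagonal $\kappa$, we have
$\mathsf A(u)=u_1u_2u_3\,\kappa_{11}\kappa_{22}\kappa_{33}$ and
$\mathsf B(\beta)=-\beta_1\beta_2\beta_3\,\kappa_{11}\kappa_{22}\kappa_{33}$. The form
$\Omega$ of the three theta functions corresponds to
$\sum\mathsf d_2\wedge\mathsf d_3$, summed cyclically, where $\mathsf d_j$ is the part
of $\mathsf d$ in the $j$-th coordinates. Its coefficients at $\omega_1\omega_2$ and
$\omega_1\bar\omega_2$ are $\sum\mathbf m_1a_2a_3$ and $\sum\mathbf n_1b_2b_3$. The
other two are $-\sum\mathbf n_1\bar b_2\bar b_3$ and
$-\sum\mathbf m_1\bar a_2\bar a_3$. Comparison with $\varphi$ gives the factors
$2,-1,-1,2$.
\end{proof}

\begin{Thm}\label{6main}
There is a constant $c\in\BQ^\times$ such that, for all $\gamma$ as in
Section~\ref{5} and all $\eta\in H^+\otimes\BC$,
\[
\int r(\xi_\gamma)\wedge\eta=c\,(2\pi i)^3\,\langle\gamma,\theta(\eta,\cdot)\rangle .
\]
\end{Thm}

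Let $S^\circ\subset S$ be the complement of a large finite union of divisors
$x^\perp$. It should avoid those with $0<Q(x)\leq\frac25$, for $x$ in a lattice
containing the supports of our Schwartz functions. It should also avoid the
divisors of the functions $t$ and $1-t$ which Theorem~\ref{2main} provides for
$\bF(0)$.

\begin{Lemma}\label{6B}
The formula of Theorem~\ref{6main} holds, with $r(\xi)$ on the left, for every
closed mixed form $\eta$ with compact support in $S^\circ$.
\end{Lemma}

\begin{proof}
For each boundary component of $A$, put $h_i=-\frac n{2\pi}\log\|\sigma_i\|$, where
$\sigma_i$ is its canonical section. Choose the smooth metrics so that on $W$, the
$h_i$ agree with the $v_j$ near the cusps. Let $\chi_T=\prod_i\chi(h_i-T)$, and write
$\theta=\theta(\eta,\cdot)$. By Lemma~\ref{6A}~(a) and Stokes' theorem on
$\widehat A$,
\[
\int\chi_T\,\gamma\wedge\theta=\pm(2\pi i)^3\int_W\chi_T\,\bF\wedge\theta\ \pm\ I_T,
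\qquad I_T=\int\db\chi_T\wedge\alpha\wedge\theta .
\]

By Lemma~\ref{6A}~(b), the integral over $W$ is a rational multiple of
$\int r(G_T(\bF))\wedge\eta$. By (B2), $G_T(F)=\log|\psi(F)|+w(F)\,g_T$, up to an
exponentially small error. Here $g_T$ is the sum of a function of $s_1$ and a
function of $s_2$. By Theorem~\ref{2main} for $\bF(0)$, the terms containing $g_T$ are
multiples of $r(g_T,\log|t|,\log|1-t|)$. Such a form is exact up to a multiple of
$\mathcal L_2(t)\,\partial\db g_T$, where $\mathcal L_2$ is the Bloch--Wigner function.
(For pluriharmonic $g_T$ this is the formula of \cite{Go} for $\{t\}_2\otimes h$. The
general case follows, since the identity involves only the first order jet of
$g_T$.) As $\partial\db g_T\wedge\eta=0$, the integral over $W$ tends to a rational
multiple of $\int r(\xi)\wedge\eta$.

It remains to show that $I_T\to0$. We use a partition of unity on $\widehat A$. In a
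chart at the boundary,
\[
Z=Z_0+\sum_i\tau_i\,p_i\,{}^tp_i ,
\]
with pairwise non-proportional $p_i\in\BZ^3$. The $y_i=\imm\tau_i$ are large, and
$Z_0$ stays in a compact subset of $\FH_3$. Real translations of the $\tau_i$
preserve $W$, so they act on the chart. The integrand of $\theta$ is a sum over
$x\in V^3$, with $z$ in a compact set. Put $m_i=Q(xp_i)$ and $R_i=R(xp_i)$. The term
of $x$ is
\[
\prod_ie(m_i\tau_i)\,e^{-2\pi y_iR_i},
\]
times a fixed Gaussian in $x$, times a form $\varphi_x$ of polynomial growth in $x$
and the $y_i$. The last two factors are invariant under the translations.

Apart from the logarithmic pole along $\widehat W$, the coefficients of
$\db\chi_T\wedge\alpha$ are $\prod e(-\frac25\tau_i)$ times smooth functions of the
$e(\tau_i/n)$. These depend boundedly on the parameters $y_i-T$. By Taylor's formula,
their Fourier coefficients of index $(-m_i)$ are
$O(\prod e^{2\pi y_i\min(m_i^+,2/5)})$. After integration over the real parts, the
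term of $x$ thus decays in $y_i$ at the rate
\[
m_i+R_i-\min(m_i^+,\tfrac25).
\]
By the choice of $S^\circ$, this rate is positive unless $xp_i=0$. Since $Q+R$ is
positive definite, it is at least $\varepsilon(m_i+R_i)$ for a fixed $\varepsilon>0$.

On the support of $\db\chi_T$, all $y_i$ are at most $T+O(1)$, and one of them, say
$y_1$, equals $T+O(1)$. So the terms with $xp_1\neq0$ contribute
$O(e^{-\varepsilon'T})$. Suppose $xp_1=0$, and choose a basis with $p_1=e_1$. The
coefficients of $\varphi$ are pluriharmonic. Hence $\varphi_x$ arises from $\varphi$ by
substituting the coordinates of $xh$, and $h^{-1}d\bar Z\,{}^th^{-1}$ for $\kappa$.
Here $\imm Z=h\,{}^th$, with $h$ upper triangular. If $x$ has rank at most one, then
$\mathbf m=\mathbf n=0$. Otherwise $xp_i\neq0$ for $i\neq1$, so the term decays
exponentially in these $y_i$. Moreover, $a,\bar a,b,\bar b$ have first coordinate
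zero, while $\mathbf m$ and $\mathbf n$ are multiples of $e_1$. So the index $1$ occurs
exactly twice in each monomial in the $\kappa_{ij}$. This gives a factor
$h_{11}^{-2}=O(1/y_1)$. Altogether $I_T=O(1/T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{6main}]
The integral $\Theta=\int_A\gamma\wedge\theta(\cdot)$ is a mixed form on $S$, of
moderate growth. We claim that $\int\Theta\wedge d\beta=0$ whenever $\beta$ has compact
support in $S$ and $d\beta$ is mixed. By Lemma~\ref{6B}, this holds if the support
lies in $S^\circ$. In particular $d_1d_2\Theta$ vanishes on $S^\circ$, hence on $S$. In
general $\beta=\beta_1+\beta_2$, where $\beta_j$ has degree one in $s_j$ and
$d_j\beta_j=0$. By a partition of unity in $s_2$, we may assume that $\beta_1$ is
supported over a small disc. Then it is the sum of a form of the same kind
supported in $S^\circ$, and a form $d_1h$. The same applies to $\beta_2$, and the
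claim follows.

Now let $\eta\in H^+\otimes\BC$. It is orthogonal to all curves, so its class in
$H^2_c(S)$ comes from a closed form $\eta_0$ with compact support in $S^\circ$. We can
take $\eta_0$ mixed. Indeed, the fibres of either projection of $S^\circ$ are
connected. The integral of $\eta_0$ over them is a constant function with compact
support, hence zero. So the two unmixed components can be removed by subtracting
exact forms.

By cutting off at the cusps in each variable, we write $\eta$ as a rapidly
convergent limit of closed mixed forms with compact support, all in the class of
$\eta_0$. By the claim, $\int\Theta\wedge\eta=\int\Theta\wedge\eta_0$. On $S^\circ$, the
regulators of $\xi$ and of its lift differ by classes of curves. So Lemma~\ref{6B}
for $\eta_0$ gives the theorem.
\end{proof}

\section{The theta lift to genus three}\label{7}

Let $K\subset O(V)(\BA_f)$ be the compact group generated by $K^0$ and the local
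transpositions $x\mapsto{}^tx$. Let $\epsilon:K\to\{\pm1\}$ be the determinant of the
component at $2$. Induce the finite part of $\pi_f\boxtimes\pi_g$ from
$GSO(V)(\BA_f)$ to $GO(V)(\BA_f)$. Let $\mathbf v$ be the vector of type $\epsilon$ whose
value at $1$ is the product of the new vectors. It generates an irreducible
representation $\varpi$, defined over $k$.

Let $\CA$ be the space of cuspidal harmonic mixed forms on
\[
O(V)(\BQ)\,\backslash\,(\FH\times\FH)\times O(V)(\BA_f).
\]
The integral $\theta(\eta,\phi)$ makes sense for $\eta\in\CA$. Let
$\widetilde O\subset GO(V)(\BA_f)$ consist of the elements whose multiplier $\nu$ lies in
$\BQ_{>0}$. It acts on $\CA$ and on $\CS(V^3)$. It also acts rationally on $H_!$, by
rescaling $Z$, in such a way that $\theta$ is equivariant.

By Frobenius reciprocity, $\Hom_{\widetilde O}(\varpi,\CA)$ is the multiplicity space of
$\varpi$ in the corresponding space of forms for $GO(V)$. Strong multiplicity one
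\cite{JS} therefore gives
\[
\Hom_{\widetilde O}(\varpi,\CA)=H^+\otimes\BC .
\]
The map attached to $\eta$ sends $\mathbf v$ to the form of type $\epsilon$ which
restricts to $\eta-\iota^*\eta$ on $Y\times Y$, where $\iota$ exchanges the factors. (For
$f=g$ we have $\iota^*\eta=-\eta$, which is the reason for the sign $\epsilon$.) Since
$O(V)(\BA_f)=O(V)(\BQ)K$, the theta integral of this form against a function $\phi$ of
type $\epsilon$ is a fixed rational multiple of $\theta(\eta,\phi)$.

The similitude $\delta=(\mathrm{diag}(-1,1),1)$ has multiplier $-1$. It fixes
$\mathbf v$, and acts on $\FH\times\FH$ by $s_1\mapsto-\bar s_1$. The form
\[
B(\eta,\eta')=\int\eta\wedge\delta^*\eta'
\]
on $H^+$ is rational, alternating and non-degenerate.

\begin{Thm}\label{7main}
(a) The forms $\theta(\eta,\phi)$ are cuspidal. There is an absolute constant
$c\in\BQ(i)^\times$ such that for $\eta,\eta'\in H^+\otimes\BC$, and for rational
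$\phi,\phi'$ of type $\epsilon$,
\[
\langle\theta(\eta,\phi),\theta(\eta',\phi')\rangle
=c\,\pi^{-8}L(M,3)\,z(\phi,\phi')\,B(\eta,\eta').
\]
Here $z(\phi,\phi')$ lies in $k$, and is not always zero.\\
(b) There is a $k$-structure $H^\theta$ on $H^+\otimes\BC$ such that the class of
$\theta(\eta,\phi)$ in $H_!$ is rational for all $\eta\in H^\theta$ and all rational
$\phi$ of type $\epsilon$.
\end{Thm}

We first describe the situation at infinity. Let $D^\pm$ be the discrete series of
$SL_2(\BR)$ of weight $\pm2$, and $\Pi^\pm$ their theta lifts to $O(2,2)$. These contain
the $O(2)\times O(2)$-types of $b_1^2$ and of $a_1^2$. The representations $\Pi^\pm$ and
$\Pi^\pm\otimes\det$ are all the extensions of the two discrete series of $SO(2,2)$ with
trivial infinitesimal character. The types occurring in $\varphi$ are those of $b_1^2$
and $a_1^2$, twisted by $\det$. So forms in $\CA$ generate $\Pi^\pm\otimes\det$ at
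infinity. By the conservation relation \cite{SZ}, the first occurrences of a
representation and of its twist by $\det$ are in genera adding up to four. Thus
$\Pi^\pm\otimes\det$ first occurs in genus three.

\begin{proof}[Proof of Theorem~\ref{7main}~(a)]
The global lifts to genus one and two vanish, so $\theta(\eta,\phi)$ is cuspidal by the
tower property. The Rallis inner product formula \cite[\S\S1, 11]{GQT} then applies to
the pair $(O_4,Sp_6)$. It equates the inner product of two lifts, for the Tamagawa
measure, with the product over all places of the integrals over $O(V)$ of a matrix
coefficient of the Weil representation against one of the lifted representation.

The volume of $Sp_6(\BZ)\backslash\FH_3$ for $dX\,dY/\det Y^4$ lies in $\pi^6\BQ$. This
cancels the factor $(4\pi)^{-6}$ from our two kernels. The similitude $\delta$ turns the
Weil representation into its complex conjugate. Hence our pairing is
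$\beta(\eta,\eta')\,Z(\phi,\phi')$, where $\beta$ comes from the infinite place, and
\[
Z(\phi,\phi')=\int_{O(V)(\BA_f)}(h\phi,\phi'\circ\delta)\,(h\mathbf v,\mathbf v)\,dh .
\]
The unramified factors of $Z$ are those of $L(M,3)/\zeta(4)\zeta(6)$. Each other factor
is a convergent value of a zeta integral. That integral is a rational function of
$p^{-s}$, whose expansion has coefficients in $k$. So $Z\in\pi^{-10}L(M,3)\,k$. By the
conservation relation, all local lifts to genus three are non-zero. By \cite{GQT}, $Z$
is then not identically zero.

The substitution $h\mapsto\delta h^{-1}\delta$ shows that $Z$ is symmetric. The cup
product is alternating, and hence so is $\beta$. Thus $\beta$ is a multiple of $B$. To
find the factor, take $\eta$ of type $(2,0)+(0,2)$, and $\eta'=\delta^*\bar\eta$. By
Lemma~\ref{6A}~(b), the coefficients of $\varphi$ arise from the Gaussian by
$\BQ(i)$-rational elements of the enveloping algebra. So their inner products lie in
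$\BQ(i)$. By Schur's lemma, it suffices to compute the local integral for the highest
weight vector $a_1^2\mathbf m_1$, normalized to length one.

Consider a point of $\FH\times\FH$ at distances $t_1,t_2$ from the base point. Put
$x_j=\sinh^2(t_j/2)$ and $c_\pm=\cosh\frac12(t_1\pm t_2)$, so that $c_+c_-=1+x_1+x_2$.
Our vector is killed by all the coefficients of $\mathsf d'$. So its matrix coefficient
is $(c_+c_-)^{-3}$ times its coefficient for $\mathrm{diag}(c_+^{-1},c_-^{-1})$, acting
on both planes. This equals
\[
(c_+c_-)^{-4}\Bigl(\frac{c_++c_-}{2c_+c_-}\Bigr)^2
=\frac{(1+x_1)(1+x_2)}{(1+x_1+x_2)^6}.
\]
The coefficient of the discrete series is $(1+x_1)^{-1}(1+x_2)^{-1}$, and the hyperbolic
measure is $(4\pi)^2dx_1dx_2$. The integral is
\[
(4\pi)^2\int_0^\infty\!\!\int_0^\infty\frac{dx_1\,dx_2}{(1+x_1+x_2)^6}=\frac{4\pi^2}5 .
\]
So $\beta\in\BQ(i)^\times\pi^2B$, as claimed.
\end{proof}

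For (b), we have to show that theta lifts exhaust their part of $H_!$. The components of
a $(0,3)$-form of weight two have the $U(3)$-types $(2,-1,-1)$ and $(1,1,-2)$. We call
these two types \emph{relevant}. Both have degree four in the sense of \cite{Ho}.

\begin{Lemma}\label{7A}
Let $\Sigma$ be an irreducible subrepresentation of the discrete spectrum of $Sp_6$,
which contributes a harmonic $(0,3)$-form of weight two. Suppose that $\Sigma_f$ or its
dual is the theta lift of a constituent of $\varpi|_{O(V)(\BA_f)}$. Then $\Sigma$ is
cuspidal. Its theta lift to $O(V)$ is non-zero and cuspidal, with component
$\Pi^\pm\otimes\det$ at infinity.
\end{Lemma}

\begin{proof}
Call a representation of $Sp_{2j}(\BR)$ \emph{old} if it is a subquotient of one induced
from $|\cdot|^{s_1}\otimes\dots\otimes|\cdot|^{s_{j-1}}\otimes D^\pm$. The only weight of a
relevant type with two even entries is $(0,0,0)$. So by Frobenius reciprocity,
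$\Sigma_\infty$ is not old. On the other hand, suppose that a representation of $O(2,2)$
or $O(4)$ is the lift of $D^\pm$. Then all its lifts are old, as one sees by restricting
Schwartz functions to $0\times\dots\times0\times V_\BR$.

At almost all $p$, the standard Satake parameters of $\Sigma$ are $p,1,p^{-1}$ and those
of $\pi_f\times\pi_g$, which have absolute value one. We use the following theorem of
Kudla and Rallis \cite[Thm.~7.2.5]{KR}. Let $\sigma$ be cuspidal on $Sp_{2j}$, and suppose
that its partial standard $L$-function has a pole at $s_0>0$. Then $\sigma$ has a non-zero
lift to some quadratic space of dimension $2j+2-2s_0$ and trivial discriminant.

We apply this with $(j,s_0)=(2,1)$ and $(3,2)$, so the dimension is four. In both cases the
Satake parameters will exclude a lift to a smaller space, so the lift is cuspidal. It has
trivial infinitesimal character, and is tempered almost everywhere. Hence its component at
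infinity is $\Pi^\pm$, $\Pi^\pm\otimes\det$, or a character of $O(4)$.

Suppose that $\Sigma$ is not cuspidal, and take a non-zero cuspidal constant term. By
square integrability, its first block $\tau|\det|^s$, on $GL_m$, has $s<0$. So this block
contains the Satake parameter $p$, and its other parameters have absolute value one. Then
$\tau$ has a parameter of absolute value $p^{1-1/m}$, and the bound of \cite{JS} forces
$m=1$. The remaining datum, on $Sp_4$, has the parameters of
$(\pi_f\boxtimes\pi_g)\boxplus1$. This isobaric sum has a cuspidal constituent of degree
four if $g\neq f$, and of degree three if $g=f$ \cite{Ra}. By \cite{JS}, two cases remain.
In the first, the datum is $1\otimes\sigma$ with $\sigma$ cuspidal on $SL_2$, and the
infinitesimal character gives $\sigma_\infty=D^\pm$. In the second, it is a cuspidal
$\sigma$ on $Sp_4$, whose $L$-function has a pole at $1$. Then $\sigma_\infty$ is a lift
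from the list above. Neither $\Pi^\pm\otimes\det$ nor the determinant of $O(4)$ occurs in
genus two, so $\sigma_\infty$ is old. In both cases $\Sigma_\infty$ is old, a contradiction.

So $\Sigma$ is cuspidal, and its $L$-function has a pole at $2$. By the conservation
relation, $\Sigma_p$ cannot lift to two different quaternary spaces of trivial
discriminant. Hence the space given by Kudla and Rallis is isomorphic to $V$ at all finite
places, and therefore over $\BQ$. Since $\Sigma_\infty$ is not old, its lift is not
$\Pi^\pm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{7main}~(b)]
Let $\varpi'$ be a constituent of the semisimple representation $\varpi|_{O(V)(\BA_f)}$.
We claim that $\theta$ induces a bijection
\[
\Hom_{O(V)(\BA_f)}(\varpi',\CA)\longrightarrow
\Hom_{O(V)(\BA_f)\times Sp_6(\BA_f)}\bigl(\varpi'\otimes\CS(V^3),H_!\bigr).
\]
It is injective by the inner product formula, as in (a). By Howe duality \cite{GT}, the
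target is the multiplicity space in $H_!$ of the lift of $\varpi'$. For surjectivity, it
thus suffices to show that every non-zero square integrable harmonic form of the dual type
pairs non-trivially with some $\theta(\eta,\phi)$.

Lemma~\ref{7A} applies to the representations $\Sigma$ generated by such a form. The minimal
degree of the types of $\Pi^\pm\otimes\det$ is four, so the relevant type of $\Sigma_\infty$
has minimal degree. The coefficients of $\varphi$ span the joint harmonics of the relevant
types. By \cite[\S4]{Ho}, the relevant type therefore occurs once in $\Sigma_\infty$, and
the theta pairing is non-zero on $\varphi$ and this type. Together with the non-vanishing of
the global lift of each $\Sigma$, this proves the claim.

Now take the product over all constituents, and pass to invariants under $\widetilde O$. We
get
\[
H^+\otimes\BC\ \cong\
\Hom_{\widetilde O,\,Sp_6(\BA_f)}\bigl(\varpi\otimes\CS(V^3),H_!\bigr).
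\]
The right hand side is finite-dimensional, and stable under the semilinear action of
$\mathrm{Aut}(\BC)$. Let $H^\theta$ be its set of fixed points, and evaluate at $\mathbf v$.
\end{proof}

\section{Beilinson's conjecture}\label{8}

We can now put the pieces together.

\begin{Thm}\label{8main}
Let $f,g$ be newforms of weight two and trivial character, without complex multiplication.
Assume that $g=f$, or that $g$ is not a twist of $f$. Put $M=M(f)\otimes M(g)$. Then there
is a two-dimensional $k$-subspace $P\subset H^3_{\CM/\BZ}(M,\BQ(3))$ such that the regulator
induces an isomorphism $P\otimes\BR\cong H^+\otimes\BR$, and
\[
\Lambda^2_k\,r(P)=\pi^{-2}L(M,3)\cdot\Lambda_k^2H^+ .
\]
\end{Thm}

\begin{proof}
Let $\gamma$ run through the rational classes of type $\epsilon$ in
$(H\otimes\CS(V^3))^{Sp_6(\BZ)}$. By Theorem~\ref{5main}, the $\xi_\gamma$ are integral. By
Theorems~\ref{6main} and \ref{7main}~(b), their regulators lie in
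$(2\pi i)^3(H^\theta)^\vee$, where the dual is taken for the intersection form. By
Theorem~\ref{7main}~(a), no non-zero $\eta\in H^\theta$ is orthogonal to all of them. So they
span this $k$-space. Choose $P$ in the span of the $\xi_\gamma$, mapping isomorphically onto
it.

Let $\eta_1,\eta_2$ be a basis of $H^\theta$. Serre duality is rational, so
Theorem~\ref{7main} gives
\[
c\,\pi^{-8}L(M,3)\,B(\eta_1,\eta_2)\in k^\times .
\]
Let $r_1,r_2\in r(P)$ be the dual basis, multiplied by $(2\pi i)^3$. Then
$B(r_1,r_2)\,B(\eta_1,\eta_2)$ lies in $\pi^6k^\times$. Hence
\[
B(r_1,r_2)\in c\,\pi^{-2}L(M,3)\,k^\times .
\]
Regulators are real, so the constant $c\in\BQ(i)^\times$ is rational.
\end{proof}

\begin{Rem}
This is the predicted formula. Write
$H^3_\CD=H_{dR}(M)_\BR/(2\pi i)^3H^-_\BR$, where $H^-$ is the other eigenspace of complex
conjugation. We have $\det H_{dR}(M)=(2\pi i)^4\det H_B(M)$. So Deligne's rational structure
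on $\det H^3_\CD$ is $(2\pi i)^{-2}\Lambda^2H^+$. According to the conjecture \cite{DS}, the
motivic structure is $L(M,3)$ times this one.
\end{Rem}

\begin{Cor}\label{8cor}
Let $E$ be an elliptic curve over $\BQ$ without complex multiplication. There are classes
$\xi_1,\xi_2\in H^3_{\CM/\BZ}(\Sym^2h^1(E),\BQ(3))$ such that
\[
\BQ\cdot r(\xi_1)\wedge r(\xi_2)=L(\Sym^2E,3)\cdot\Lambda^2H^+ .
\]
In particular, this group has dimension at least two, and its real regulator is surjective.
\end{Cor}

\begin{proof}
Take for $f=g$ the newform attached to $E$. Then $M$ is the sum of $\Sym^2h^1(E)$ and the
Lefschetz motive. The latter contributes $K_3(\BQ)\otimes\BQ=0$ to motivic cohomology, and
the factor $\zeta(2)\in\pi^2\BQ^\times$ to $L(M,3)$.
\end{proof}

\begin{Rem}
Theorem~\ref{8main} applies equally to $h^1(E)\otimes h^1(E')$, for elliptic curves over
$\BQ$ without complex multiplication which are not isogenous over $\overline\BQ$. If $E$ has
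complex multiplication, its symmetric square is the sum of the motives of a Hecke character
and of a twisted Dirichlet character. These are covered by \cite{De} and by Borel's theorem.
\end{Rem}

\end{document}
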